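\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.8in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\I}{\mathbb I}
\newcommand{\M}{\mathbb M}
\newcommand{\DD}{\mathbb D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
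\newcommand{\T}{\mathcal T}
\renewcommand{\phi}{\varphi}
\allowdisplaybreaks

\title[Strange attractors between rotating cylinders]{Strange attractors for two-dimensional Navier-Stokes flow between rotating cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the unforced incompressible Navier-Stokes equations in a closed planar container, stirred by identical circular cylinders that spin about fixed axes at a common constant speed. We prove that every smooth flow on a closed manifold occurs, up to an arbitrarily small $C^1$ error, on an attracting invariant manifold of such a system. In particular, these systems can have hyperbolic strange attractors. The main step is a homogenization theorem that produces Brinkman laws with an arbitrary, possibly negative, friction matrix.
\end{abstract}
\maketitle

\section{Introduction}
In 1971, Ruelle and Takens \cite{RT} proposed that the irregular motion of a steadily driven viscous fluid takes place on a strange attractor of the Navier-Stokes equations. One of their examples was the flow between rotating cylinders. There the walls are rigid and impermeable, no body force acts, and all energy enters through the no-slip condition. Experiments and computations support their picture, but proofs are scarce, and the existence of strange attractors in hydrodynamics appears in Yudovich's list of open problems \cite{Yudovich}.\\

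The rigorous results can be grouped by the model they treat. For the Euler equations, Torres de Lizaur \cite{TdL}, building on Tao \cite{Tao}, approximated any flow on a closed manifold by the dynamics on an invariant manifold. The fluid then fills a Riemannian manifold of high dimension. Vakulenko \cite{Vak1,Vak2} obtained all hyperbolic dynamics for Marangoni and Oberbeck-Boussinesq convection, where the fluid is coupled to a temperature with an adjustable distributed source. For the Navier-Stokes equations on the torus, Cadiot \cite{Cadiot} recently gave a computer-assisted proof of a transverse homoclinic orbit under Kolmogorov forcing. This yields a chaotic invariant set, which is not shown to be attracting. With a suitable steady force and a weak noise, Lian, Liu, Lu, and Zhang \cite{LLLZ} proved positivity of the top Lyapunov exponent and obtained random SRB measures.\\

To our knowledge, the literature contains no proof of a strange attractor for a \emph{closed and unforced} flow driven by the steady motion of rigid walls. We give one here, and show that such flows approximate all smooth flows on closed manifolds. The container and the viscosity are arbitrary. We choose only the number, positions, and senses of rotation of the cylinders, together with one radius and one angular speed. Since no free function is left in the equations, we create free functions by homogenization. Fixed holes of critical size give a positive Brinkman friction \cite{CM,Allaire}, and holes with prescribed velocities give a force as well \cite{DGR,HMS}. We obtain the force from Jeffery's pairs of counter-rotating cylinders \cite{Jeffery}. We then show that a critical hole at the centre of a weak vortex can have \emph{negative} friction. The reason is that the vortex turns the mean velocity through a large angle over the many scales that separate the hole from its neighbours.

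Our test functions extend the divergence-free logarithmic cut-offs of Bravin \cite{Bravin} and Ne\v casov\'a and Oschmann \cite{NO}, with the scalar profile replaced by the solution of a linear system in the variable $\log r$. We iterate homogenization limits inside a closed class, as Camar-Eddine and Seppecher \cite{CES} did in elasticity. For the limit equations we use Pol\'a\v cik's realization of vector fields \cite{Polacik}, following the scheme of \cite{Vak2}: create many neutral modes, prescribe their linear coupling, and reduce the dimension by fast relaxation.\\

\paragraph{\textbf{Notation.}} We write $x^\perp=Jx=(-x_2,x_1)$ and $\nabla^\perp=J\nabla$. The symmetric part of the Jacobian matrix $\nabla w$ is $\DD w$, and $\fb(u,v,\phi)=\int (u\cdot\nabla v)\cdot\phi\dd x$. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$. For a smooth bounded domain $\Omega$, the spaces $V(\Omega)$ and $H(\Omega)$ are the closures in $W^{1,2}$ and $L^2$ of the set $C_{c,\sigma}^\infty(\Omega)$ of divergence-free test fields. Their elements are extended by zero, and $P_\Omega$ is the orthogonal projection onto $H(\Omega)$. The constant hidden in $\lesssim$ does not depend on the parameter that is sent to its limit.

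\section{The model, semiflows, and the main results}
We first describe the fluid system and the limit equations that will come out of it. We then say in which sense they contain a given dynamics.

\subsection{The stirred container and the Navier-Stokes equations}
Let $D\subset\R^2$ be a smooth bounded domain and $\nu>0$. A \emph{rotor array} consists of disjoint closed discs $\overline{B_{r_0}(z_i)}\subset D$, $1\le i\le N$, with a common radius $r_0$, of signs $\sigma_i=\pm1$, and of one number $\omega>0$. In the fluid domain $D_*=D\setminus\bigcup_i\overline{B_{r_0}(z_i)}$ we consider
\begin{align}\label{NSE}
\begin{cases}
\del_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \div u=0&\text{in }(0,\infty)\times D_*,\\
u=0&\text{on }(0,\infty)\times\del D,\\
u=\sigma_i\omega(x-z_i)^\perp&\text{on }(0,\infty)\times\del B_{r_0}(z_i).
\end{cases}
\end{align}
The boundary velocity is tangential, so the phase space is $H(D_*)$. We denote the solution operator by $\cS(t)$.

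The limit equations are the Brinkman systems
\begin{align}\label{Br}
\del_tw+w\cdot\nabla w+\nabla p=\Delta w-\M w+f,\quad\div w=0\text{ in }\Omega,\quad w=0\text{ on }\del\Omega.
\end{align}
Here $\Omega\subset D$ is a smooth domain, $\M\in C(\overline\Omega;\R^{2\times2})$, and $f\in C(\overline\Omega;\R^2)$. No sign or symmetry is required of $\M$.

After subtraction of a smooth solenoidal extension of the boundary velocity, both problems have the weak form
\begin{align}\label{abs}
\frac{\mathrm d}{\mathrm dt}(w,\phi)+\fa(w,\phi)+\fb(w,w,\phi)=F(\phi)\quad\forall\phi\in V(\Omega),\qquad w(0)=P_\Omega w_0.
\end{align}
In \eqref{abs}, $F\in V(\Omega)'$, and $\fa$ is a bounded bilinear form with $\fa(w,w)+\lambda\|w\|^2\ge c\|\nabla w\|^2$ for some $c,\lambda>0$. By the classical two-dimensional theory \cite{Temam}, every $w_0\in L^2(D)$ gives a unique solution in $C([0,\infty);H(\Omega))\cap L^2_{\rm loc}([0,\infty);V(\Omega))$. It is a $C^1$ function of $w_0$, and its derivative solves the linearized equation. We write $\T[\Omega,\M,f]$ for the solution operator of \eqref{Br}, acting in this way on $L^2(D)$.

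\subsection{Invariant manifolds and main results}
Throughout, $\cM$ is a smooth compact manifold without boundary.
\begin{defin}\label{def}
A \emph{semiflow} on a Hilbert space $X$ is a family of $C^1$ maps $\T(t):X\to X$, $t>0$, such that $\T(t+s)=\T(t)\T(s)$ and $(t,w,z)\mapsto(\T(t)w,\mathrm D\T(t)(w)z)$ is continuous.
\begin{itemize}
\item We write $\T_n\to\T$ if $\T_n(t)w-\T(t)w$ and the operator norm of its derivative in $w$ tend to zero, uniformly for bounded $w$ and for $t$ in compact subsets of $(0,\infty)$.
\item Let $Y$ be a $C^1$ vector field on $\cM$. We say that $\T$ \emph{carries} $Y$ if there is a $C^1$ embedding $j:\cM\to X$ with $\T(t)\circ j=j\circ\exp(tY)$ whose image is normally attracting. This means that there are $C\ge1$ and $\lambda>\mu\ge0$ such that, for $w\in j(\cM)$ and $t\ge1$,
\begin{align}\label{NA}
\begin{aligned}
\dist\big(\mathrm D\T(t)(w)z,\,T_{\T(t)w}j(\cM)\big)&\le Ce^{-\lambda t}\|z\|&&\text{for }z\in X,\\
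\|\mathrm D\T(t)(w)z\|&\ge C^{-1}e^{-\mu t}\|z\|&&\text{for }z\in T_wj(\cM).
\end{aligned}
\end{align}
\end{itemize}
\end{defin}

Such a manifold attracts one of its neighbourhoods in $X$ exponentially fast, see Appendix~\ref{apA}. Our main result reads as follows.

\begin{theorem}\label{thm1}
Let $D\subset\R^2$ be a smooth bounded domain, $\nu>0$, $Y$ a smooth vector field on $\cM$, and $\delta>0$. Then there is a rotor array in $D$ such that the semiflow of \eqref{NSE} on $H(D_*)$ carries a vector field $\tilde Y$ with $\|\tilde Y-Y\|_{C^1}<\delta$. The array can be chosen so that
\begin{align}\label{small}
Nr_0<\delta,\qquad Nr_0^2\omega/\nu<\delta.
\end{align}
\end{theorem}

A hyperbolic attractor survives a $C^1$-small change of the vector field, up to orbit equivalence \cite[Chapter~18]{KH}. Moreover, an attractor within a normally attracting manifold is an attractor in the whole phase space. Hence we have the following

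\begin{cor}
Let $D$ and $\nu$ be arbitrary. Every hyperbolic attractor of a smooth flow on a closed manifold is orbit equivalent to an attractor of \eqref{NSE}, with open basin in $H(D_*)$, for some rotor array. This includes the suspended Smale-Williams solenoid and transitive Anosov flows of arbitrarily high dimension.
\end{cor}

The number $N$ is very large and we give no bound for it. In particular, we claim nothing about the classical geometry of two concentric cylinders. Theorem~\ref{thm1} rests on the following homogenization result.

\begin{theorem}\label{thm2}
Let $\nu=1$ and $\delta>0$, and let $(\Omega,\M,f)$ be as in \eqref{Br}. Then there are rotor arrays satisfying \eqref{small}, with fluid domains $D_n$ and solution operators $\cS_n$, and fields $W_n\in L^2(D)$, such that the semiflows
\begin{align}\label{transl}
w\mapsto\cS_n(t)P_{D_n}(W_n+w)-W_n
\end{align}
converge to $\T[\Omega,\M,f]$.
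\end{theorem}

If $u$ solves \eqref{NSE} with viscosity $1$, then $\nu u(\nu t,x)$ solves it with viscosity $\nu$ and angular speed $\nu\omega$. Replacing $Y$ by $Y/\nu$ and decreasing $\delta$, we may thus assume $\nu=1$ from now on.

\section{Uniform bounds and compactness}
The next lemma reduces convergence of semiflows to statements that do not involve time.

\begin{lemma}\label{lem:conv}
Let $\T_n$ be the semiflows of problems \eqref{abs} with data $(\Omega_n,\fa_n,F_n)$, and let $(\Omega,\M,f)$ be as in \eqref{Br}. Assume the following, uniformly in $w\in V(\Omega_n)$.
\begin{itemize}
\item[(H1)] For some fixed $c,\lambda>0$, we have $|w|_n^2:=\fa_n(w,w)+\lambda\|w\|^2\ge c\|\nabla w\|^2$. Also, $|F_n(w)|\lesssim\|\nabla w\|$.
\item[(H2)] $\|w\|_{L^2(D\setminus\Omega)}\le o(1)|w|_n$.
\item[(H3)] For each $\phi\in C_{c,\sigma}^\infty(\Omega)$ there are $\phi_n\in V(\Omega_n)$ with $\phi_n\weak\phi$ in $V(D)$, $F_n(\phi_n)\to\int_\Omega f\cdot\phi\dd x$, and
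\begin{align*}
\Big|\fa_n(w,\phi_n)-\int_\Omega\nabla w:\nabla\phi+\M w\cdot\phi\dd x\Big|\le o(1)\|\nabla w\|.
\end{align*}
\end{itemize}
Then $\T_n\to\T:=\T[\Omega,\M,f]$.
\end{lemma}
\begin{proof}
Let $w_{0n}\weak w_0$ and $z_{0n}\weak z_0$ in $L^2(D)$, and let $t_n\to t\in(0,T)$. It suffices to show that, along a subsequence,
\begin{align}\label{seq}
\T_n(t_n)w_{0n}\to\T(t)w_0,\qquad \mathrm D\T_n(t_n)(w_{0n})z_{0n}\to\mathrm D\T(t)(w_0)z_0\quad\text{in }L^2(D).
\end{align}
Indeed, \eqref{seq} then holds for the constant sequence $\T$ as well, and uniform convergence follows by contradiction.

The solutions $w_n(s)=\T_n(s)w_{0n}$ satisfy
\begin{align}\label{en}
\frac{\mathrm d}{\mathrm ds}\|w_n\|^2+|w_n|_n^2\le2\lambda\|w_n\|^2+C.
\end{align}
Hence $\sup_{s\le T}\|w_n\|^2+\int_0^T|w_n|_n^2\dd s\lesssim1$. By (H3) and Ladyzhenskaya's inequality, the functions $(w_n,\phi_n)$ are bounded in $W^{1,2}(0,T)$. Along a subsequence there is thus a weakly continuous $w:[0,T]\to H(\Omega)$, with $w(0)=P_\Omega w_0$, such that $(w_n,\phi)\to(w,\phi)$ uniformly on $[0,T]$ for every $\phi\in H(\Omega)$.

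Let $\Pi_m$ project onto the first $m$ vectors of an orthonormal basis of $H(\Omega)$. For every $\gamma>0$ there is $m$ such that
\begin{align*}
\|v-\Pi_mv\|\le\gamma|v|_n\quad\text{for all }n\ge m,\ v\in V(\Omega_n).
\end{align*}
Otherwise, by (H1), (H2), and Rellich's theorem, normalized counterexamples would have a strong $L^2$ limit point in $V(\Omega)$, which is impossible. It follows that $w_n\to w$ strongly in $L^2(0,T;L^2(D))$. The convergence is then also strong in $L^2(0,T;L^4(D))$ and weak in $L^2(0,T;V(D))$. Since $\phi_n\to\phi$ in $L^4(D)$, we can pass to the limit in each term of \eqref{abs}. By uniqueness, $w(s)=\T(s)w_0$.

Along a further subsequence, $w_n(s)\to w(s)$ in $L^2(D)$ for almost every $s$. For such $s<t$, inequality \eqref{en} gives
\begin{align*}
\limsup_{n\to\infty}\Big(\|w_n(t_n)\|^2+\int_s^{t_n}|w_n|_n^2\Big)\le\|w(s)\|^2+C(t-s).
\end{align*}
Let $s\uparrow t$ and use $(w_n(t_n),w(t))\to\|w(t)\|^2$. We obtain the first part of \eqref{seq}, and also
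\begin{align}\label{equi}
\lim_{s\uparrow t}\limsup_{n\to\infty}\int_s^{t_n}\|\nabla w_n\|^2=0.
\end{align}

The solutions $z_n$ of the linearized problems satisfy
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\|z_n\|^2+|z_n|_n^2\le C(1+\|\nabla w_n\|^2)\|z_n\|^2.
\end{align*}
By the same compactness argument, they converge in the senses above to the solution $z$ of the linearized limit problem. Gr\"onwall's inequality on $(s,t_n)$ and \eqref{equi} give $\limsup_n\|z_n(t_n)\|\le\|z(t)\|$. This proves the second part of \eqref{seq}.
\end{proof}

\section{Logarithmic test functions}\label{sec:test}
We now build the functions needed in (H3). Fix a smooth domain $\Omega\subset D$ and a number $\kappa_0>0$. For small $\e>0$ set
\begin{align*}
L=\frac{4\pi}{\kappa_0\e^2},\qquad a=\e^2e^{-L}.
\end{align*}
Let $m_1,\dots,m_k\in C(\overline\Omega)$ be nonnegative, with sum at most $1$. Among the closed squares of the lattice $\e\mathbb Z^2$ that lie in $\Omega$, we select squares $Q_i$, $i\in K_\e$, and give each a \emph{type} in $\{1,\dots,k\}$. We do this so that the characteristic function of the squares of type $l$ converges weakly$^*$ to $m_l$. For instance, one may fill blocks of side about $\sqrt\e$ in the required proportions. Note that $|K_\e|\lesssim L$.

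Let $x_i$ be the centre of $Q_i$. On the annulus $A_i=\{a<|x-x_i|<\e^2\}$ we use polar coordinates $(r,\theta)$ about $x_i$, the frame $e_r$, $e_\theta=Je_r$, and the variable
\begin{align*}
s=L^{-1}\log(r/a)\in(0,1),\qquad\text{so that}\qquad \mathrm dx=Lr^2\dd s\dd\theta.
\end{align*}
In this section and the next, a prime denotes $\mathrm d/\mathrm ds$, and $\langle\cdot\rangle$ is the mean over $\theta$. For $w\in V(\Omega)$ we put $y_i(s)=\langle w\rangle$ on $A_i$, and
\begin{align*}
[w]^2=\|\nabla w\|^2+L^{-1}\sum_i|y_i(0)|^2.
\end{align*}

\begin{lemma}\label{lem:mean}
Let $w\in V(\Omega)$ and $L\ge1$. Then, with an absolute constant $C$,
\begin{gather}
\langle(\curl w)e_\theta\rangle=\frac{y_i'}{Lr},\qquad\langle(\DD w)e_\theta\rangle=-\frac{Jy_i'}{2Lr},\label{id}\\
\sum_i\bigg(\frac1L\|y_i\|_{W^{1,2}(0,1)}^2+\int_{A_i}\frac{|w-y_i|^2}{r^2}+\frac{|w|^2}{L^2r^2}\dd x\bigg)\le C[w]^2.\label{hardy}
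\end{gather}
Moreover, for each $\phi\in C(\overline\Omega;\R^2)$ and each type $l$, we have uniformly in $w$
\begin{align}\label{trace}
\begin{split}
\e^2\sum_{i\text{ of type }l}\phi(x_i)\cdot y_i(1)&=\int_\Omega m_l\,\phi\cdot w\dd x+o(1)\|\nabla w\|,\\
\e^2\sum_i|y_i(1)|^2&\le2\|w\|^2+o(1)\|\nabla w\|^2.
\end{split}
\end{align}
\end{lemma}
\begin{proof}
Set $q=\langle(\curl w)e_\theta\rangle$. Applying $\nabla w=\DD w+\frac12(\curl w)J$ to $e_r$ and $e_\theta$ and averaging, we find
\begin{align*}
\del_ry_i=\langle(\DD w)e_r\rangle+\tfrac12q,\qquad0=\langle(\DD w)e_\theta\rangle+\tfrac12Jq.
\end{align*}
The matrix $\DD w$ is symmetric and trace-free, so it anticommutes with $J$. Thus $\langle(\DD w)e_r\rangle=\frac12q$, and \eqref{id} follows. Poincar\'e's inequality on circles and Jensen's inequality give
\begin{align*}
\int_{A_i}\frac{|w-y_i|^2}{r^2}\dd x+\frac{2\pi}L\int_0^1|y_i'|^2\dd s\le\int_{A_i}|\nabla w|^2\dd x.
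\end{align*}
Together with $|y_i(s)|\le|y_i(0)|+\|y_i'\|_{L^2(0,1)}$, this proves \eqref{hardy}. Finally, radial integration from $\e^2$ to $\e/2$ and the Poincar\'e and trace inequalities in $Q_i$ yield
\begin{align*}
\Big|y_i(1)-\e^{-2}\int_{Q_i}w\dd x\Big|\lesssim|\log\e|^{1/2}\|\nabla w\|_{L^2(Q_i)}.
\end{align*}
Summing over $i$ gives \eqref{trace}. The first error is uniform in $w$ because the unit ball of $V(\Omega)$ is compact in $L^2$.
\end{proof}

Next, we place a weak vortex in each annulus. To each type we attach a matrix $G=\vartheta J+S$, where $\vartheta\in\R$ and $S$ is symmetric and trace-free. We assume that
\begin{align*}
\cR(G)=\Big(\int_0^1e^{-sG}\dd s\Big)^{-1}
\end{align*}
exists, in which case so does $\cR(-G)=e^{-G}\cR(G)$. Let $G_i=\vartheta_iJ+S_i$ be the matrix attached to $Q_i$. Choose $\eta\in C_c^\infty(0,1)$ with $0\le\eta\le1$, $\eta=1$ on $[\e,1-\e]$, and $|\eta'|\lesssim\e^{-1}$. We define $U_\e\in C_{c,\sigma}^\infty(\bigcup_iA_i)$ on $A_i$ by
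\begin{align}\label{U}
\begin{split}
U_\e&=-\frac{2\vartheta_i\eta(s)}{Lr}e_\theta-\frac2L\nabla^\perp\big(\eta(s)\,e_r\cdot S_ie_\theta\big)\\
&=-\frac{2\eta}{Lr}\big(\vartheta_ie_\theta+2(e_r\cdot S_ie_r)e_r\big)+O\Big(\frac\e{Lr}\Big).
\end{split}
\end{align}
The Navier-Stokes operator linearized at $U_\e$ has the bilinear form
\begin{align}\label{aeps}
\fa_\e(w,\phi)=\int_\Omega\nabla w:\nabla\phi-2U_\e\cdot(\DD\phi)w\dd x.
\end{align}

For a smooth curve $z:[0,1]\to\R^2$ that is constant near both ends, we put on $A_i$
\begin{align*}
\Phi_i[z]=\nabla^\perp\big(z(s)\cdot(x-x_i)^\perp\big)=z+L^{-1}(z'\cdot e_\theta)e_\theta.
\end{align*}
This field is divergence-free and joins the constants $z(0)$ and $z(1)$ smoothly. When $z$ is a scalar profile times a fixed vector, this is the construction of \cite{Bravin,NO}. Differentiation gives
\begin{align}\label{dPhi}
\curl\Phi_i[z]=\frac{2z'\cdot e_\theta}{Lr}+O\Big(\frac{|z''|}{L^2r}\Big),\quad
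\DD\Phi_i[z]=\frac{z'\cdot e_r}{Lr}(e_r\otimes e_r-e_\theta\otimes e_\theta)+O\Big(\frac{|z''|}{L^2r}\Big).
\end{align}

\begin{lemma}\label{lem:test}
For each $\phi\in C_{c,\sigma}^\infty(\Omega)$ there are $\phi_\e\in C_{c,\sigma}^\infty(\Omega)$, vanishing on all $B_a(x_i)$, such that $\phi_\e\weak\phi$ in $V(\Omega)$ and, uniformly in $w\in V(\Omega)$,
\begin{align}\label{key}
\fa_\e(w,\phi_\e)=\int_\Omega\nabla w:\nabla\phi\dd x+\kappa_0\e^2\sum_i\phi(x_i)\cdot\big(\cR(G_i)y_i(1)-\cR(-G_i)y_i(0)\big)+o(1)[w].
\end{align}
\end{lemma}
\begin{proof}
Write $\phi=\nabla^\perp\psi$, and let $\psi_i$ be the first-order Taylor polynomial of $\psi$ at $x_i$. Fix a smooth function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The field
\begin{align*}
\hat\phi=\phi-\sum_i\nabla^\perp\big(\chi(|x-x_i|/\e^2)(\psi-\psi_i)\big)
\end{align*}
equals $\phi(x_i)$ on $B_{\e^2}(x_i)$. The gradient of $\hat\phi-\phi$ is bounded and supported in a set of measure $O(\e^2)$, so $\|\nabla(\hat\phi-\phi)\|\lesssim\e$. Let
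\begin{align*}
z_i(s)=\Big(\int_0^s\eta(\tau)e^{\tau G_i^T}\dd\tau\Big)\Big(\int_0^1\eta(\tau)e^{\tau G_i^T}\dd\tau\Big)^{-1}\phi(x_i).
\end{align*}
We set $\phi_\e=0$ in $B_a(x_i)$, $\phi_\e=\Phi_i[z_i]$ in $A_i$, and $\phi_\e=\hat\phi$ elsewhere. We have $|z_i'|\lesssim1$, $|z_i''|\lesssim\e^{-1}$, and $\sum_i\int_{A_i}(Lr)^{-2}\dd x\lesssim1$. Hence $\phi_\e$ is bounded in $V(\Omega)$ and converges weakly to $\phi$. Also, the remainders in \eqref{dPhi} have total $L^2$ norm $O(\e)$.

On $V(\Omega)$ we have $\int\nabla w:\nabla\phi_\e=\int\curl w\curl\phi_\e$. By \eqref{id} and \eqref{dPhi}, therefore,
\begin{align*}
\int_\Omega\nabla w:\nabla\phi_\e\dd x=\int_\Omega\nabla w:\nabla\phi\dd x+\frac{4\pi}L\sum_i\int_0^1z_i'\cdot y_i'\dd s+O(\e)[w].
\end{align*}
In the second term of \eqref{aeps}, we replace $w$ by $y_i$ and drop the remainders in \eqref{U} and \eqref{dPhi}. By \eqref{hardy}, this costs $O(\e)[w]$. Since $\langle(e_r\cdot Se_r)e_r\otimes e_r\rangle=\frac14S$ and $\langle e_r\otimes e_\theta\rangle=-\frac12J$, the mean of the remaining integrand is
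\begin{align*}
\frac{4\eta}{L^2r^2}\Big\langle(z_i'\cdot e_r)\big(2(e_r\cdot S_ie_r)\,e_r\cdot y_i-\vartheta_i\,e_\theta\cdot y_i\big)\Big\rangle=\frac{2\eta}{L^2r^2}\,z_i'\cdot G_iy_i.
\end{align*}
Altogether,
\begin{align*}
\fa_\e(w,\phi_\e)=\int_\Omega\nabla w:\nabla\phi\dd x+\frac{4\pi}L\sum_i\int_0^1z_i'\cdot(y_i'+\eta G_iy_i)\dd s+O(\e)[w].
\end{align*}
Let $\bar z_i$ be defined like $z_i$, with $1$ in place of $\eta$. Then $z_i'-\bar z_i'\to0$ and $\eta\to1$ in $L^2(0,1)$, uniformly in $i$. By \eqref{hardy}, replacing $z_i$ by $\bar z_i$ and $\eta$ by $1$ costs $o(1)[w]$. As $\bar z_i''=G_i^T\bar z_i'$, the integrand becomes $(\bar z_i'\cdot y_i)'$. It remains to note that $\bar z_i'(1)=\cR(G_i)^T\phi(x_i)$, $\bar z_i'(0)=\cR(-G_i)^T\phi(x_i)$, and $4\pi/L=\kappa_0\e^2$.
\end{proof}

\section{Convergence to Brinkman systems}
This section proves Theorem~\ref{thm2}. Fix $\delta>0$, and let $\cC$ be the set of all limits of semiflows \eqref{transl} coming from arrays that satisfy \eqref{small}. The convergence in Definition~\ref{def} is metrizable, so $\cC$ is closed. It is also invariant under translations: if $\T\in\cC$ and $U\in L^2(D)$, then $w\mapsto\T(t)(U+w)-U$ belongs to $\cC$. We show in three steps that $\cC$ contains every $\T[\Omega,\M,f]$.

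\subsection{Limit for pairs of rotors}
Two equal counter-rotating cylinders in Stokes flow generate a uniform stream at infinity \cite{Jeffery}. We record one explicit case. With $\xi=x_1+\mathrm ix_2$ and $\sigma=\log(|\xi+1|^2/|\xi-1|^2)$, let
\begin{align}\label{Jef}
\Psi=\tfrac{17}8\sigma-\sinh\sigma+x_1\big(\cosh\sigma-\tfrac{17}8\big)=-\tfrac98x_1+\zeta,\qquad\zeta=\tfrac{17}8\sigma+4x_1\operatorname{Re}\frac1{\xi^2-1}.
\end{align}
The second expression shows that $\Delta\Psi=\operatorname{Re}h$ with $h=-16\xi/(\xi^2-1)^2$. Thus $\nabla^\perp\Psi$ solves the Stokes equations for $\xi\ne\pm1$, with pressure $\operatorname{Im}h$. At infinity, $\nabla^k\zeta=O(|x|^{-1-k})$.

The curves $\sigma=\pm\log4$ are the circles of radius $\frac43$ about $(\pm\frac53,0)$, and they enclose the two singularities. On them $\cosh\sigma=\frac{17}8$ and $|x_1||\nabla\sigma|=\frac32$. By the first expression in \eqref{Jef}, the gradient $\nabla\Psi=x_1\sinh\sigma\,\nabla\sigma$ is normal to these circles and has the constant length $\frac{45}{16}$. As $\Psi$ is odd in $x_1$, the two discs rotate rigidly with opposite angular velocities.

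\begin{lemma}\label{lem:force}
If $\kappa\in C(\overline D)$ is positive and $f\in C(\overline D;\R^2)$, then $\T[D,\kappa\I,f]\in\cC$.
\end{lemma}
\begin{proof}
We use Section~\ref{sec:test} with $\Omega=D$, $\kappa_0=\max\kappa$, and all $G_i=0$. Fix $\beta>2\max|f|/\min\kappa$. There are four types, labelled by the vectors $b=\pm\beta e_1,\pm\beta e_2$, with densities
\begin{align*}
m_b=\frac1{\kappa_0}\Big(\frac\kappa4+\frac{f\cdot b}{2\beta^2}\Big),\qquad\text{so that}\qquad\kappa_0\sum_bm_b=\kappa,\quad\kappa_0\sum_bm_b\,b=f.
\end{align*}
Let $b_i$ be the label of $Q_i$. We shrink the flow \eqref{Jef} by the factor $a/4$ and centre it at $x_i$. We then rotate it and multiply it by a constant, so that it takes the form $b_i+\nabla^\perp\zeta_i$. Its discs lie in $B_a(x_i)$ and have radius $r_0=a/3$ and surface speed $r_0\omega=5\beta/2$. Together they form a rotor array, which satisfies \eqref{small} for small $\e$. Call its fluid domain $D_\e$.

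We extend the boundary velocity by $W_\e=W^1_\e+W^2_\e$ in $D_\e$, where
\begin{align*}
W_\e^1=\sum_i\nabla^\perp\big(\chi(2|x-x_i|/\e^2)\zeta_i\big).
\end{align*}
The field $W_\e^2\in V(D)$ equals $b_i$ in $B_a(x_i)$, equals $\Phi_i[z]$ with $z(s)=b_i\int_s^1\eta\big/\int_0^1\eta$ in $A_i$, and vanishes elsewhere. It is bounded in $V(D)$ and tends weakly to zero. The field $W_\e$ is uniformly bounded and its support has measure $O(\e^2)$, so $W_\e\to0$ in $L^4$. With the pressure cut off by the same function, $W_\e^1$ solves the Stokes equations in $D_\e$ up to a residual of size $O(a^2\e^{-8})$. Hence
\begin{align}\label{W1}
\Big|\int_{D_\e}\nabla W_\e^1:\nabla\phi\dd x\Big|\le o(1)\|\nabla\phi\|\quad\text{for }\phi\in V(D_\e).
\end{align}

The difference $w=u-W_\e$ solves \eqref{abs} in $D_\e$ with
\begin{align*}
\fa(w,\phi)&=\int_{D_\e}\nabla w:\nabla\phi-2W_\e\cdot(\DD\phi)w\dd x,\\
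F(\phi)&=\int_{D_\e}(W_\e\otimes W_\e-\nabla W_\e):\nabla\phi\dd x.
\end{align*}
Since $W_\e\in H(D_\e)$, this semiflow has the form \eqref{transl}. The terms containing $W_\e$ without a derivative tend to zero in norm. Together with \eqref{W1} and the bound on $W_\e^2$, this gives (H1). Condition (H2) is void.

A field $w\in V(D_\e)$ vanishes on a fixed fraction of $B_a(x_i)$. By scaling, $|y_i(0)|\lesssim\|\nabla w\|_{L^2(B_a(x_i))}$. Thus $[w]\lesssim\|\nabla w\|$ and $\e^2\sum_i|y_i(0)|\lesssim\e\|\nabla w\|$. From \eqref{key} and \eqref{trace} we get
\begin{align*}
\fa(w,\phi_\e)=\int_D\nabla w:\nabla\phi+\kappa w\cdot\phi\dd x+o(1)\|\nabla w\|.
\end{align*}
We apply \eqref{key} once more, now to $W_\e^2$, for which $y_i(0)=b_i$ and $y_i(1)=0$. This gives
\begin{align*}
F(\phi_\e)=\kappa_0\e^2\sum_i\phi(x_i)\cdot b_i+o(1)\to\int_Df\cdot\phi\dd x.
\end{align*}
So (H3) holds, and Lemma~\ref{lem:conv} applies.
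\end{proof}

\subsection{Limit of large friction}
Let $\Omega\subset D$ be a smooth domain, and extend $f\in C(\overline\Omega;\R^2)$ continuously to $\overline D$. Consider $\T[D,\kappa_n\I,f]\in\cC$ with $\kappa_n=\frac1n+n\dist(\cdot,\Omega)$. Condition (H1) is clear, and (H3) holds with $\phi_n=\phi$ and $\M=0$. If $|w|_n\le1$, then $w$ is bounded in $L^4(D)$ and $\int_D\dist(x,\Omega)|w|^2\dd x\le\frac1n$, which gives (H2). Therefore
\begin{align}\label{wall}
\T[\Omega,0,f]\in\cC\quad\text{for every smooth domain }\Omega\subset D\text{ and every }f\in C(\overline\Omega;\R^2).
\end{align}

\subsection{Limit for holes inside vortices}
We return to the setting of Section~\ref{sec:test} and put $\Omega_\e=\Omega\setminus\bigcup_i\overline{B_a(x_i)}$. The vortex term in \eqref{aeps} has the same order as the viscous term, so constants matter in the next lemma.

\begin{lemma}\label{lem:gard}
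There is an absolute constant $s_0>0$ with the following property. If $|\vartheta_i|\le\frac{3\pi}2$ and $|S_i|\le s_0$ for all $i$, then for small $\e$
\begin{align*}
\fa_\e(w,w)\ge\tfrac1{10}\|\nabla w\|^2-C\kappa_0\|w\|^2\quad\text{for all }w\in V(\Omega_\e).
\end{align*}
\end{lemma}
\begin{proof}
Here $y_i(0)=0$, so $[w]=\|\nabla w\|$. By \eqref{hardy}, the part of $U_\e$ containing $S_i$ contributes at most $(Cs_0+o(1))\|\nabla w\|^2$, with $C$ absolute. In the other part we replace the undifferentiated $w$ by $y_i$, at the cost $O(L^{-1})\|\nabla w\|^2$. By \eqref{id}, what is left of the vortex term is
\begin{align*}
\frac{4\pi}L\sum_i\vartheta_i\int_0^1\eta\,y_i'\cdot Jy_i\dd s.
\end{align*}
For a closed curve $y$ on $[0,1]$, Wirtinger's inequality gives $|\int_0^1y'\cdot Jy|\le\frac1{2\pi}\int_0^1|y'|^2$. We apply it to $y_i(s)-sy_i(1)$, whose derivative has $L^2$ norm at most that of $y_i'$. Moreover, $\int_0^1(1-\eta)|y_i'||y_i|\le\sqrt{2\e}\int_0^1|y_i'|^2$. Since $|\vartheta_i|/2\pi\le\frac34$, Young's inequality yields
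\begin{align*}
\Big|\vartheta_i\int_0^1\eta\,y_i'\cdot Jy_i\dd s\Big|\le\frac45\int_0^1|y_i'|^2\dd s+C|y_i(1)|^2.
\end{align*}
On the other hand, Bessel's inequality $\langle g^2\rangle\ge2|\langle ge_\theta\rangle|^2$ and \eqref{id} show that
\begin{align*}
\frac{4\pi}L\sum_i\int_0^1|y_i'|^2\dd s\le\|\curl w\|^2=\|\nabla w\|^2.
\end{align*}
With \eqref{trace}, we arrive at $\fa_\e(w,w)\ge(\frac15-Cs_0-o(1))\|\nabla w\|^2-C\kappa_0\|w\|^2$.
\end{proof}

Choose a basis $S^1,S^2$ of the symmetric trace-free matrices with $|S^1|,|S^2|\le s_0$. Let $G^1,\dots,G^7$ be the matrices $0$, $\pm\frac{3\pi}2J$, $\pm S^1$, $\pm S^2$. If $S$ has the eigenvalues $\pm\varsigma$, then
\begin{align*}
\cR(0)=\I,\qquad\cR\big(\pm\tfrac{3\pi}2J\big)=\tfrac{3\pi}4(-\I\pm J),\qquad\cR(S)=\tfrac12S+\tfrac\varsigma2\coth\big(\tfrac\varsigma2\big)\I.
\end{align*}
The nonnegative combinations of the first three matrices fill the span of $\I$ and $J$. Hence those of all seven fill $\R^{2\times2}$. Splitting the entries of a given $\M\in C(\overline\Omega;\R^{2\times2})$ into positive and negative parts, we can write
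\begin{align*}
\M=\kappa_0\sum_{l=1}^7m_l\,\cR(G^l)
\end{align*}
with continuous $m_l\ge0$. We take $\kappa_0$ so large that $\sum_lm_l\le1$, and use these seven types.

By \eqref{wall}, the semiflow $\T[\Omega_\e,0,f-\Delta U_\e+U_\e\cdot\nabla U_\e]$ lies in $\cC$ for each small $\e$, and so does its translate by $U_\e$. This translate is the semiflow of \eqref{abs} in $\Omega_\e$, with the form $\fa_\e$ and the force $f$. Lemma~\ref{lem:gard} gives (H1), and (H2) holds because $\Omega_\e\subset\Omega$. Since $y_i(0)=0$, condition (H3) follows from \eqref{key} and \eqref{trace}. By Lemma~\ref{lem:conv}, we have $\T[\Omega,\M,f]\in\cC$. This proves Theorem~\ref{thm2}.\qed

\begin{rem}
In general, $\cR(\vartheta J)=\frac\vartheta2(\cot(\frac\vartheta2)\I+J)$. The friction turns negative when $|\vartheta|$ passes $\pi$, whereas the coercivity argument works up to $2\pi$. The value $\frac{3\pi}2$ lies between these two thresholds.
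\end{rem}

\section{Dynamics of the homogenized equations}
It remains to realize a given vector field by a Brinkman system. We work in the unit disc $B$ with polar coordinates $(r,\theta)$, and a prime now denotes $\mathrm d/\mathrm dr$. A solenoidal field has \emph{frequency} $k$ if its stream function has the form $\psi_1(r)\cos k\theta+\psi_2(r)\sin k\theta$.

\subsection{Neutral modes}
We call a matrix field \emph{radial} if it equals $F_1(r)e_r\otimes e_r+F_2(r)e_\theta\otimes e_\theta$. Its quadratic form is invariant under rotations and reflections. It therefore couples neither different frequencies nor cosine with sine modes.

\begin{lemma}\label{lem:ring}
Let $\mathcal A=\{\rho_0<r<\rho_1\}$ with $\rho_0>0$, and let $k_*\ge1$. There is a radial field $\mathbb F\in C_c^\infty(\mathcal A;\R^{2\times2})$ such that $\int\mathbb Fw\cdot w\dd x\le\|\nabla w\|^2$ on $V(\mathcal A)$, with equality exactly on a two-dimensional space of some frequency $k>k_*$.
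\end{lemma}
\begin{proof}
On the separable Banach space of continuous radial fields that vanish on $\del\mathcal A$, consider the continuous convex function
\begin{align*}
\Lambda(\mathbb F)=\sup\Big\{\int\mathbb Fw\cdot w\dd x:\ w\in V(\mathcal A),\ \|\nabla w\|=1\Big\}.
\end{align*}
When positive, it is the top eigenvalue of a compact symmetric operator on $V(\mathcal A)$.

Take $F_2=0$ and $F_1=h^{-2}g((\rho_1-r)/h)$, where $0\le g\in C_c^\infty(0,1)$ equals $1$ on $[\frac13,\frac23]$. Testing with a fixed solenoidal bump scaled to size $h$ shows $\Lambda\gtrsim1$ as $h\to0$. If $w$ has frequency at most $k_*$, then $\del_r(rw_r)=-\del_\theta w_\theta$ and the boundary condition give $\|w_r\|\lesssim hk_*\|w\|\lesssim h^2k_*\|\nabla w\|$, with norms taken on $\{r>\rho_1-h\}$. For such $w$ the quotient is $O(h^2)$. Hence there is a nonempty open set of $\mathbb F$ on which $\Lambda>0$ and the top eigenspace contains only frequencies above $k_*$.

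By Mazur's theorem, a continuous convex function on a separable Banach space is G\^ateaux differentiable on a dense set. Choose such a point in our open set. Each maximizer $w$ defines the subgradient $\tilde{\mathbb F}\mapsto\int\tilde{\mathbb F}w\cdot w\dd x$, and all these subgradients coincide. For two maximizers with stream functions $\psi\cos k\theta$ and $\tilde\psi\cos l\theta$, this means $k|\psi|=l|\tilde\psi|$ and $|\psi'|=|\tilde\psi'|$. On an interval where $\psi\psi'\ne0$, we read off $k=l$. The space of profiles is one-dimensional, since otherwise some normalized $\tilde\psi$ would vanish at a point where $\psi$ does not.

Thus the top eigenspace is two-dimensional and has a single frequency $k>k_*$. This property is stable under small radial perturbations. We approximate $\mathbb F$ by a smooth compactly supported radial field and divide by $\Lambda$.
\end{proof}

Let $\M_0$ be a smooth symmetric matrix field on $\overline B$. We write $A=P_B(-\Delta+\M_0)$ for the associated self-adjoint operator on $H(B)$, and $\mathcal B(u,v)=P_B(u\cdot\nabla v)$. Let $P_E$ be the orthogonal projection onto $E=\ker A$. If $P_E\mathcal B(v,v)=0$ on $E$, we define a cubic map $\mathcal N:E\to E$ by
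\begin{align}\label{cubic}
\mathcal N(v)=P_E\big(\mathcal B(v,g)+\mathcal B(g,v)\big),\qquad g=A^{-1}\mathcal B(v,v)\in E^\perp.
\end{align}

\begin{lemma}\label{lem:spec}
For each $d\ge1$ there is $\M_0$ such that $A\ge0$ and the following hold.
\begin{itemize}
\item[(a)] $P_E\mathcal B(v,v)=0$ for all $v\in E$.
\item[(b)] Every linear map of $E$ has the form $v\mapsto P_E(\mathbb Kv)$ with $\mathbb K\in C^\infty(\overline B;\R^{2\times2})$.
\item[(c)] For every homogeneous cubic map $q:\R^d\to\R^d$ there are linear maps $I:\R^d\to E$ and $\Pi:E\to\R^d$ with $\Pi I=\mathrm{id}$ and $\Pi\mathcal N(Ix)=q(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the space spanned by the linear and the cubic forms on $\R^d$, and let $m=\dim\mathcal P$. Take annuli $\mathcal A_1,\dots,\mathcal A_m$ centred at the origin, with disjoint closures in $B$. Lemma~\ref{lem:ring} provides fields $\mathbb F_j$ on them whose frequencies satisfy $k_{j+1}>3k_j$. Let $\varrho\ge0$ be a smooth radial function whose zero set is $\bigcup_j\overline{\mathcal A_j}$. For $\mu\in\R^m$, consider on $V(B)$ the forms
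\begin{align*}
\fa^{n,\mu}(w,\phi)=\int_B\nabla w:\nabla\phi+\Big(n\varrho\I-\sum_j\mu_j\mathbb F_j\Big)w\cdot\phi\dd x.
\end{align*}
As $n\to\infty$, they increase to a form $\fa^{\infty,\mu}$ with domain $V_\infty=\bigoplus_jV(\mathcal A_j)$. By Rellich's theorem and the min-max principle, each eigenvalue converges, also within a fixed frequency. The eigenvalues are uniformly Lipschitz in $\mu$, so the convergence is locally uniform.

Let $\lambda_j^n(\mu)$ be the lowest eigenvalue of frequency $k_j$. On a small cube centred at $(1,\dots,1)$, the number $\lambda_j^\infty(\mu)$ has the sign of $1-\mu_j$. Indeed, in this frequency the form is positive definite on every annulus other than $\mathcal A_j$. For large $n$, the Poincar\'e-Miranda theorem gives $\mu^n$ in the cube with $\lambda_j^n(\mu^n)=0$ for all $j$. Necessarily $\mu^n\to(1,\dots,1)$.

Write $\fa^n=\fa^{n,\mu^n}$, and let $\fa^\infty$ be the limit form. The latter is nonnegative, with a kernel $E_\infty$ of dimension $2m$. So the $(2m+1)$-st eigenvalue of $\fa^n$ stays above a positive constant, while at least $2m$ eigenvalues vanish. Thus $\fa^n\ge0$, its kernel $E_n$ is spanned by
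\begin{align*}
v_j^n=\nabla^\perp(\psi_j^n\cos k_j\theta)\quad\text{and}\quad\nabla^\perp(\psi_j^n\sin k_j\theta),\qquad1\le j\le m,
\end{align*}
and $\fa^n(w,w)\gtrsim\|\nabla w\|^2$ on $E_n^\perp$. We normalize $\|v_j^n\|=1$ and choose signs so that $v_j^n\weak v_j^\infty$ in $V(B)$. Here $v_j^\infty$ is the cosine mode of $\mathcal A_j$. We take for $\M_0$ the coefficient of $\fa^n$, with $n$ large.

Property (a) holds because no sum $\pm k_i\pm k_j\pm k_l$ vanishes.

For (b), let $\alpha,\beta$ range over $\{\pm1,\dots,\pm m\}$. Set $k_{-j}=-k_j$, $\psi_{\pm j}=\psi_j^n$, and $u_\alpha=\nabla^\perp(\psi_\alpha e^{\mathrm ik_\alpha\theta})$. By duality, we must show that the matrix fields $u_\alpha\otimes u_\beta$ are linearly independent. In the polar frame they depend on $\theta$ through $e^{\mathrm i(k_\alpha+k_\beta)\theta}$, so each value of $k_\alpha+k_\beta$ can be treated separately. Note that
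\begin{align}\label{det}
\det(u_\alpha,u_\beta)=-\mathrm ir^{-1}e^{\mathrm i(k_\alpha+k_\beta)\theta}(k_\alpha\psi_\alpha\psi_\beta'-k_\beta\psi_\beta\psi_\alpha').
\end{align}
If this is not identically zero, then $u_\alpha\otimes u_\beta$ and $u_\beta\otimes u_\alpha$ are independent.

A nonzero sum $k_\alpha+k_\beta$ determines the set $\{\alpha,\beta\}$, and the case $\alpha=\beta$ is trivial. Each $\psi_\alpha$ solves a regular fourth-order equation on $(0,1]$ with $\psi_\alpha(1)=\psi_\alpha'(1)=0$. It therefore vanishes at $r=1$ to an order $o_\alpha\in\{2,3\}$. The leading coefficient of \eqref{det} at $r=1$ is a nonzero multiple of $k_\alpha o_\beta-k_\beta o_\alpha$. For $|\alpha|\ne|\beta|$ this is not zero, since $k_{j+1}>3k_j$. The sum zero corresponds to the $2m$ fields $u_\alpha\otimes u_{-\alpha}$, which converge in $L^1$ as $n\to\infty$. Their limits are independent, because the annuli are disjoint and \eqref{det} becomes a multiple of $\psi_j^\infty(\psi_j^\infty)'\not\equiv0$. This proves (b) for large $n$.

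For (c), fix $\xi\in\R^m$ and let $v^n=\sum_j\xi_jv_j^n$. For the corresponding fields $g^n$ in \eqref{cubic}, both $\|\nabla g^n\|$ and $\fa^n(g^n,g^n)$ are bounded. Hence $g^n\weak\sum_j\xi_j^2g_j$ in $V(B)$, where $g_j\in V(\mathcal A_j)\cap E_\infty^\perp$ solves
\begin{align*}
\fa^\infty(g_j,\phi)=\fb(v_j^\infty,v_j^\infty,\phi)\quad\forall\phi\in V(\mathcal A_j).
\end{align*}
By compactness in $L^4$ and the antisymmetry of $\fb$,
\begin{align}\label{cj}
(\mathcal N(v^n),v_j^n)\to\xi_j^3\,\fb(v_j^\infty,g_j,v_j^\infty)=-c_j\xi_j^3,\qquad c_j=\fa^\infty(g_j,g_j).
\end{align}

We claim that $c_j>0$. Otherwise $g_j=0$, so $v_j^\infty\cdot\nabla\curl v_j^\infty=0$ in $\mathcal A_j$. With $\psi=\psi_j^\infty$ and $\varpi=\psi''+\psi'/r-k_j^2\psi/r^2$, this reads $\psi\varpi'=\psi'\varpi$. On a component of $\{\psi^2+(\psi')^2>0\}$ we then have $\varpi=c\psi$ with a constant $c$. This is a second-order linear equation, and $\psi=\psi'=0$ at the endpoints of the component. So $\psi$ vanishes on the component, a contradiction.

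For each $c\ne0$, the polynomials $\ell-c\ell^3$, with $\ell$ a linear form, span $\mathcal P$. We can thus choose $\ell_1,\dots,\ell_m$ successively so that the $\ell_j-c_j\ell_j^3$ form a basis. Set $Ix=\sum_j\ell_j(x)v_j^n$. By \eqref{cj}, the polynomials $p_j(x)=(Ix+\mathcal N(Ix),v_j^n)$ form a basis of $\mathcal P$ for large $n$. Write $x+q(x)=\sum_jp_j(x)\pi_j$ with $\pi_j\in\R^d$, and put $\Pi v=\sum_j(v,v_j^n)\pi_j$. Separating the degrees gives (c).
\end{proof}

\subsection{Reduction to a cubic system}
We use two facts from Appendix~\ref{apA}. By Theorem~\ref{thm:pers}, carrying a field in a given $C^1$-open set is an open condition on the semiflow. Lemma~\ref{lem:tri} allows us to add strongly contracted directions. A vector field on a Euclidean space is regarded as a semiflow after a cut-off outside a large ball.

\begin{lemma}\label{lem:ode}
Let $\mathcal U$ be a $C^1$-open neighbourhood of $Y$. There are $\M_0$ as in Lemma~\ref{lem:spec}, a linear map $K$ of $E$, and $f_0\in E$, such that
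\begin{align}\label{ode}
\dot v=\mathcal N(v)+Kv+f_0
\end{align}
carries a field in $\mathcal U$.
\end{lemma}
\begin{proof}
Embed $\cM$ in a Euclidean space, with nearest point projection $\pi$. For large $R$, the field $Y(\pi x)-R(x-\pi x)$, defined near $\cM$ and extended smoothly, carries $Y$. By the Weierstrass theorem and Theorem~\ref{thm:pers}, some polynomial field $Z$ carries a field in $\mathcal U$. Let $k\ge1$ bound its degree.

We lower the degree by Carleman's device of taking the monomials $y_\alpha=x^\alpha$, $1\le|\alpha|\le k$, as variables. The derivative of $x^\alpha$ along $Z$ has degree below $2k$, so it equals $Q_\alpha(y)$ for a polynomial $Q_\alpha$ of degree at most two. For $|\alpha|\ge2$, fix $i$ with $\alpha_i>0$ and set $d_\alpha=y_\alpha-y_{e_i}y_{\alpha-e_i}$. For $|\alpha|=1$, set $d_\alpha=0$. The system
\begin{align*}
\dot y_\alpha=Q_\alpha(y)-Rd_\alpha(y)
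\end{align*}
leaves the graph $\{d_\alpha=0\ \forall\alpha\}$ invariant and acts on it as $Z$. Along our compact manifold, the linearized equations for the defects are
\begin{align*}
\dot d_\alpha=-R(d_\alpha-x_id_{\alpha-e_i})+O\big(\max_\beta|d_\beta|\big),
\end{align*}
where the last term does not depend on $R$. The leading part is triangular. In the norm given by $\sum_\alpha\gamma^{|\alpha|}d_\alpha^2$, with $\gamma$ small and fixed, solutions decay at a rate of at least $R/2-C$. By Lemma~\ref{lem:tri}, a field $Q$ of degree at most two on some $\R^n$ carries a field in $\mathcal U$.

Let $q$ be the homogeneous cubic map of $\R^{1+n}$ with $q(1,y)=(0,Q(y))$, and apply Lemma~\ref{lem:spec} with $d=1+n$. Put $I_1y=I(1,y)$, and let $\Pi_1$ consist of the last $n$ components of $\Pi$. Then $\Pi_1I_1y=y$ and $\Pi_1\mathcal N(I_1y)=Q(y)$. The system
\begin{align*}
\dot v=\mathcal N(v)-R'(v-I_1\Pi_1v)
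\end{align*}
has the form \eqref{ode}. In the affine coordinates $y=\Pi_1v$ and $z=v-I_1y\in\ker\Pi_1$, it reads
\begin{align*}
\dot y=\Pi_1\mathcal N(I_1y+z),\qquad\dot z=-R'z+h(y,z),
\end{align*}
with $h$ independent of $R'$. We cut off all terms except $-R'z$. For bounded times and data, $z(t)$ and its derivative with respect to the data are then $O(e^{-R't}+1/R')$. By Gr\"onwall's inequality, the semiflow converges to $(y,z)\mapsto(\exp(tQ)y,0)$ as $R'\to\infty$. Theorem~\ref{thm:pers} finishes the proof.
\end{proof}

\subsection{Back to the rotor arrays}
Let $\mathcal U=\{\tilde Y:\|\tilde Y-Y\|_{C^1}<\delta\}$. Take $\M_0$, $K$, and $f_0$ from Lemma~\ref{lem:ode}, and let $\mathbb K$ represent $K$ as in Lemma~\ref{lem:spec}(b). Elements of $E$ are smooth on $\overline B$. For a new small parameter $\e$, we consider the Brinkman system $\T[B,\M_0-\e^2\mathbb K,\e^3f_0]$, that is,
\begin{align}\label{bif}
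\dot w=-Aw-\mathcal B(w,w)+\e^2P_B(\mathbb Kw)+\e^3f_0.
\end{align}

The operator $A$ is self-adjoint and nonnegative, with compact resolvent. The other terms form a polynomial map $\operatorname{dom}(A^{3/4})\times\R\to H(B)$ that vanishes to second order at $(w,\e)=0$. In this situation the centre manifold theorem with parameters applies, see \cite[Chapter~2]{HI} or \cite[Chapter~6]{Henry}. It gives a $C^5$ map $h$ from a neighbourhood of $0$ in $E\times\R$ to $\operatorname{dom}(A)\cap E^\perp$, with $h(0)=0$ and $\mathrm Dh(0)=0$, such that the graphs $\mathcal W_\e=\{v+h(v,\e)\}$ are locally invariant under \eqref{bif}.

Comparing quadratic terms in the invariance equation, we find $h=-A^{-1}\mathcal B(v,v)+O((|v|+\e)^3)$. By Lemma~\ref{lem:spec}(a), the equation on $\mathcal W_\e$ is
\begin{align*}
\dot v=\mathcal N(v)+\e^2Kv+\e^3f_0+O((|v|+\e)^4).
\end{align*}
In the variables $v/\e$ and $\e^2t$, this field converges in $C^1_{\rm loc}$ to that of \eqref{ode}. By Theorem~\ref{thm:pers}, for small $\e$ the flow on $\mathcal W_\e$ carries $\e^2Y_\e$ with $Y_\e\in\mathcal U$. On the carrying manifold we have $\|w\|_{W^{2,2}(B)}\lesssim\e$. As $\mathcal U$ is bounded, we may take $\mu\lesssim\e^2$ in \eqref{NA}.

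Along an orbit in this manifold, the linearization of \eqref{bif} is $\dot z=-Az+\mathcal E(t)z$ with $\|\mathcal Ez\|\lesssim\e\|\nabla z\|$. Put $\mathcal L(t)=1-P_E-\mathrm D_vh\,P_E$, with $\mathrm D_vh$ evaluated along the orbit, and $\zeta=\mathcal Lz\in E^\perp$. Then $z-\zeta$ is tangent to $\mathcal W_\e$. By invariance of $\mathcal W_\e$, the operator $\dot{\mathcal L}+\mathcal L(-A+\mathcal E)$ vanishes on tangent vectors. Since also $\dot{\mathcal L}\zeta=0$, we get
\begin{align*}
\dot\zeta=-A\zeta+\mathcal L\mathcal E\zeta.
\end{align*}
On $E^\perp$ we have $(A\zeta,\zeta)\gtrsim\|\nabla\zeta\|^2$, so $\|\zeta\|$ decays at a rate independent of $\e$. By Lemma~\ref{lem:tri}, the full semiflow of \eqref{bif} carries $\e^2Y_\e$ for small $\e$.

Fix $x_0\in D$ and such an $\e$ with $\Omega=B_\e(x_0)\subset D$. The scaling $w\mapsto\e^{-1}w(\e^{-2}t,\e^{-1}(x-x_0))$ turns \eqref{bif} into a Brinkman system on $\Omega$ that carries $Y_\e$ itself. By Theorems~\ref{thm2} and~\ref{thm:pers}, one of the semiflows \eqref{transl} carries a field $\tilde Y\in\mathcal U$, with some embedding $j$. The manifold $W_n+j(\cM)$ lies in the range of $\cS_n(t)$, hence in $H(D_n)$, and $\cS_n$ carries $\tilde Y$ on it. This proves Theorem~\ref{thm1}.\qed

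\appendix
\section{Persistence of normally attracting manifolds}\label{apA}
The persistence of normally hyperbolic manifolds is classical, see \cite{Fenichel,HPS} and, for semiflows in Banach spaces, \cite{BLZ}. Our semiflows are close only for times bounded away from zero, and we need closeness of the induced vector fields. We therefore include the graph transform argument in the form used above.

\begin{theorem}\label{thm:pers}
Let $\T$ carry $Y$, and let $\T_n\to\T$. Then, for large $n$, $\T_n$ carries a field $Y_n$, and $Y_n\to Y$ in $C^1$. The carrying manifold attracts one of its neighbourhoods exponentially fast.
\end{theorem}
\begin{proof}
Identify $\cM$ with its image. Fix $\tau\ge1$ so large that $p=Ce^{-\lambda\tau}$ and $q=C^{-1}e^{-\mu\tau}$ satisfy $8p<q$, and put $F_n=\T_n(\tau)$. Choose a $C^1$ bundle of nearly orthogonal complements to $T\cM$. It defines tubular neighbourhoods $O_\rho$ of radius $\rho$ and a $C^1$ retraction $\pi$ onto $\cM$ with affine fibres. For a vector $z$ at $w\in O_\rho$, let $z_h=\mathrm D\pi(w)z$ and $z_v=z-z_h$.

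By \eqref{NA} and compactness of $\cM$, there is $\Lambda>0$ with the following property. Let $0<s\le p/\Lambda$, let $\rho$ be small depending on $s$, and let $n$ be large depending on both. Then $F_n(O_\rho)\subset O_{\rho/2}$, and $\tilde z=\mathrm DF_n(w)z$ satisfies
\begin{align}\label{cone}
\|\tilde z_v\|\le2p\|z_v\|+ps\|z_h\|,\qquad\tfrac34q\|z_h\|-\Lambda\|z_v\|\le\|\tilde z_h\|\le\Lambda\|z\|.
\end{align}
In particular, the cones $\|z_v\|\le s\|z_h\|$ are invariant, and $\|\tilde z_h\|\ge\frac q2\|z_h\|$ inside them.

Let $\Gamma\subset O_\rho$ be a $C^1$ section of $\pi$ whose tangent spaces lie in the cones. The base map $\pi F_n:\Gamma\cong\cM\to\cM$ is a local diffeomorphism homotopic to a diffeomorphism, so it is a diffeomorphism. Its inverse has Lipschitz constant at most $2/q$. Thus $F_n\Gamma$ is a section of the same kind. Let $d(w,\Gamma)$ be the distance from $w$ to the point of $\Gamma$ in the same fibre. Integrating \eqref{cone} along the fibre gives
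\begin{align}\label{contr}
d(F_nw,F_n\Gamma)\le(2p+s\Lambda)\,d(w,\Gamma)\le3p\,d(w,\Gamma).
\end{align}
So the sections $\Gamma_k=F_n^k\cM$ converge uniformly to a section $\cM_n=F_n\cM_n$, which attracts $O_\rho$ exponentially.

The linear version of \eqref{contr} says that the vertical distance from a vector to a plane of dimension $\dim\cM$ in the cone is contracted by the factor $3p$. Hence the distance between two such planes, seen as graphs over $T\cM$, is contracted by $6p/q<1$. For $k\ge l$, the tangent plane of $\Gamma_k$ above $x\in\cM$ is therefore within $C(6p/q)^l$ of $\mathrm DF_n^l(w_k)T_{\pi w_k}\cM$, where $w_k\in\Gamma_{k-l}$ is the corresponding preimage. For fixed $l$, the points $w_k$ converge uniformly in $x$, since the inverse base maps are uniformly Lipschitz. It follows that $\Gamma_k\to\cM_n$ in $C^1$. The factors $3p<q/2$ give the normal attraction of $\cM_n$. Since $s$ and $\rho$ may be taken arbitrarily small, $\cM_n\to\cM$ in $C^1$.

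Now keep $\rho$ fixed. For $t\in[1,2]$ and large $n$, the set $\T_n(t)\cM_n$ lies in $O_\rho$, and $F_n$ maps it onto itself. By \eqref{contr}, it is contained in $\cM_n$. Since $F_n$ is a diffeomorphism of $\cM_n$, the semiflow restricts to a one-parameter group of $C^1$ diffeomorphisms of $\cM_n$. We transfer this group to $\cM$ by $\pi$ and call it $\Psi_n$. Writing $\Psi_n(t)=\Psi_n(1)^{-1}\Psi_n(1+t)$, we see that $\Psi_n(t)\to\exp(tY)$ in $C^1(\cM)$, uniformly for $t\in[0,1]$.

It remains to obtain a $C^1$ generator. Embed $\cM$ smoothly in a Euclidean space, with nearest point projection $\pi_0$. For small $\sigma>0$, set $g_n=\sigma^{-1}\int_0^\sigma\Psi_n(t)\dd t$. For large $n$, the map $h_n=\pi_0\circ g_n$ is a diffeomorphism that is $C^1$-close to the identity. The group $h_n\Psi_n(t)h_n^{-1}$ is the flow of the $C^1$ field
\begin{align*}
Y_n=\Big(\mathrm D\pi_0(g_n)\,\frac{\Psi_n(\sigma)-\mathrm{id}}\sigma\Big)\circ h_n^{-1}.
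\end{align*}
This field tends to $Y$ in $C^1$ if first $n\to\infty$ and then $\sigma\to0$. A diagonal choice of $\sigma$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:tri}
Let $\mathcal W\subset X$ be a finite-dimensional $C^1$ submanifold on which $\T$ acts as a local flow. Assume that this flow carries $Y$ with exponents $\lambda>\mu$. Assume also that, along the carrying manifold, the map induced by $\mathrm D\T(t)$ on $X/T\mathcal W$ has norm at most $Ce^{-\lambda't}$ for $t\ge1$, where $\lambda'>\mu$. Then $\T$ carries $Y$ in $X$.
\end{lemma}
\begin{proof}
On $X/T\cM$, the linearized time-one map is bounded and block triangular. Its diagonal blocks act on $T\mathcal W/T\cM$ and on $X/T\mathcal W$. The product of $k$ such maps along an orbit therefore has norm at most $Cke^{-k\min(\lambda,\lambda')}$. This gives \eqref{NA} with any exponent strictly between $\mu$ and $\min(\lambda,\lambda')$.
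\end{proof}

\end{document}
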